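\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\bs}{\mathbin{\natural}}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\title[Subgroups of small index in the mapping class group]{Subgroups of small index in the mapping class group are congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K20, 20F38, 20E18.}
\keywords{Mapping class group, finite index subgroup, congruence subgroup}
\begin{document}

\begin{abstract}
Let $\M(S_{g,n})$ be the mapping class group of a compact oriented surface of genus $g$ with $n\le 1$ boundary components. Ivanov conjectured that all its finite index subgroups are congruence subgroups. For large $g$ we prove this for every subgroup of index at most $2^{g^2/2500}$. We also describe these subgroups in terms of finite covers of the unit tangent bundle. In particular, every maximal subgroup in this range is the stabiliser of a regular cover whose deck group is a power of a simple group. The earlier classification, due to Berrick, Gebhardt and Paris, ends below index $4^g$.
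\end{abstract}
\maketitle

\section{Introduction}
Let $S_{g,n}$ be a compact oriented surface of genus $g$ with $n\le1$ boundary components. Its \emph{mapping class group} $\M(S_{g,n})$ consists of the isotopy classes of orientation preserving diffeomorphisms fixing the boundary pointwise. Let $\pi$ be the fundamental group of $S_{g,1}$, based on the boundary. A subgroup of $\M(S_{g,1})$ is a \emph{congruence subgroup} if it contains the kernel of $\M(S_{g,1})\to\mathrm{Aut}(\pi/N)$ for some characteristic subgroup $N$ of finite index in $\pi$. For $S_{g,0}$ one uses outer automorphisms instead.

Ivanov \cite{Iva} conjectured that every subgroup of finite index is a congruence subgroup. This is known for hyperbolic surfaces of genus at most $2$ \cite{DDH,Asada,Boggi}. In higher genus it is known for subgroups containing a term of the Johnson filtration \cite{BL,Kl}. In another direction, Berrick, Gebhardt and Paris \cite{BGP}, improving on \cite{Paris}, showed that for $g\ge4$ the only proper subgroups of index less than $5\cdot2^{g-2}(2^{g-1}-1)$ are the stabilisers of spin structures. These have indices $2^{g-1}(2^g\mp1)$. Szepietowski \cite{Sz} obtained the analogue for nonorientable surfaces, and Kielak and Pierro \cite{KP} proved that $\Sp(2g,\Z_2)$ is the smallest nontrivial quotient of $\M(S_{g,n})$ for $g\geq 3$.

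The range of \cite{BGP} ends below $4^g$. At index $C^g$ with larger $C$ the picture is much richer. For instance, Dunfield and Thurston \cite{DT} found actions of exponential degree whose image is the full alternating group. We address the following question.

\medskip
\emph{What are the subgroups of $\M(S_{g,n})$ of index exponential in $g$, or larger, and are they congruence subgroups?}
\medskip

\noindent Our main result is the following.

\begin{theorem}\label{ThmA}
Let $g$ be sufficiently large and $n\in\{0,1\}$. Every subgroup of $\M(S_{g,n})$ of index at most $2^{g^2/2500}$ is a congruence subgroup.
\end{theorem}

To describe these subgroups it is enough to consider $\M=\M(S_{g,1})$, of which $\M(S_{g,0})$ is a quotient. The group $\M$ acts on the fundamental group $\Pi$ of the unit tangent bundle of $S_{g,1}$. For a homomorphism $\varphi\colon\Pi\to G$ set
\[
\M_\varphi=\{f\in\M\mid\varphi\circ f=\varphi\},\qquad
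\M_{\ker\varphi}=\{f\in\M\mid f(\ker\varphi)=\ker\varphi\}.
\]
If $G$ is finite, both groups have index at most $|G|^{2g}$. The subgroups of \cite{BGP} arise when $G=\Z_2$ and $\varphi$ is nontrivial on the fibre.

\begin{theorem}\label{ThmB}
Let $g$ be sufficiently large, and let $H$ be a subgroup of $\M(S_{g,1})$ of index $m\le2^{g^2/2500}$.
\begin{enumerate}
\item There is an epimorphism $\varphi\colon\Pi\to G$ with $|G|\le m^{6/g}$ such that
\[[\M_\varphi,\M_\varphi]\subseteq H\subseteq\M_{\ker\varphi}.\]
\item If $H$ is maximal, then $H=\M_{\ker\varphi}$ for some epimorphism $\varphi$ from $\Pi$ onto a direct power of a finite simple group, possibly abelian.
\end{enumerate}
\end{theorem}

The proof goes as follows. An averaging estimate with exponentially small error (Lemma \ref{avg}) and a commutator argument show that $H$ contains many quotients of two Dehn twists. It follows that $H$ contains the slides of one handle along all loops in the kernel of some $\varphi$ with small image. Such a $\varphi$ is trivial on most of the surface, and the complex of handles on which it is trivial is simply connected. This gives Theorem \ref{ThmB}. It also lets us extend the action on the cosets of $H\cap\M_\varphi$ to a surface of twice the genus. There the congruence property reduces to a statement about framed surfaces, which follows from Morita's formula for the Casson invariant.

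Several ideas are borrowed. The commutator argument is modelled on Bochert's \cite{Boch} for symmetric groups, and Lemma \ref{avg} is in the spirit of de Finetti's theorem. The decomposition of a surface in Subsection \ref{sub_sigma} is that of Harr, Vistrup and Wahl \cite{HVW}, and our complex is a variant of the tethered complexes of \cite{HV}. For homomorphisms from $\pi$ to a finite group $G$, trivial handles and stability were obtained in \cite{DT,Put} when the genus is at least of the order of $|G|$. We need them in genus of the order of $\log|G|$. Lemma \ref{central} is close to Kent's theorem \cite{Kent} that the congruence kernel centralises braids.

We do not prove Ivanov's conjecture in full, nor the nonorientable analogues of our theorems. The constant $2500$ is not optimised. However, the method cannot go beyond a quadratic exponent, because Lemma \ref{fix} fails for the regular action of $\Sp(2g,\Z_2)$.

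\section{Preliminaries}
\subsection{Conventions.}
Logarithms are to base $2$. Mapping classes are composed from right to left, and paths from left to right. For a subsurface $W$ we write $\M(W)$ for the group of mapping classes supported in $W$. We use the change of coordinates principle and the Birman exact sequence as in \cite{FM}. The \emph{density} of a subset $A$ of a finite set $X$ is $|A|/|X|$. From now on the letter $n$ no longer counts boundary components.

\subsection{The surfaces $\Sigma_n$.}\label{sub_sigma}
Let $\Sigma_n$ be the double cover of the rectangle $[0,n]\times[0,1]$ branched at the points $z_i=(i-\frac12,\frac12)$, and set $\Gamma_n=\M(\Sigma_n)$. It has genus $\lfloor(n-1)/2\rfloor$, with one boundary component for $n$ odd and two for $n$ even. The lower side of the rectangle lifts to two intervals $p$ and $q$, which lie on different boundary components if $n$ is even. For an interval $I\subseteq\{1,\dots,n\}$, let $\Sigma_I$ be the preimage of the unit squares centred at $z_i$, $i\in I$, and set $\Gamma_I=\M(\Sigma_I)$. Groups attached to disjoint intervals commute.

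An \emph{arc} of $\Sigma_n$ means an embedded arc from $p$ to $q$, up to isotopy through such arcs. Let $\rho_i$ be the arc lying over the vertical segment below $z_i$. The stabiliser of $\rho_1$ is $\Gamma_{[2,n]}$. For $n$ even, $\Gamma_n$ is transitive on arcs.

Let $c_i$ be the curve lying over $[z_i,z_{i+1}]$, and $T_i$ its Dehn twist. The direction of all twists is fixed by the rule $T_i(\rho_i)=\rho_{i+1}$. The twists $T_1,\dots,T_{k-1}$ generate a braid group $B_k$, which is also generated by the twists about the curves $T_{j-1}\cdots T_2(c_1)$, $2\le j\le k$. Any increasing sequence of $k$ of the arcs $\rho_i$ is the image of $(\rho_1,\dots,\rho_k)$ under a braid.

For $J=\{j_1<\dots<j_k\}$ with $k$ odd, let $\rho_J$ be the arc which follows $\rho_{j_1}$ towards $q$, runs beside $q$ to $\rho_{j_2}$, follows it back towards $p$, runs beside $p$ to $\rho_{j_3}$, and so on.

\subsection{The unit tangent bundle.}
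Let $F$ be a surface with a marked boundary interval; for $\Sigma_n$ this is $p$. Let $\Pi(F)$ be the fundamental group of its unit tangent bundle, based at the inward normals along the interval. We have $\Pi(F)\cong\langle\zeta\rangle\times\pi_1(F)$, where $\zeta$ is the fibre. A curve or arc $c$ has a tangent lift $\tilde c$. The twist $T_c$ changes a path in the unit tangent bundle by inserting $\tilde c^{\pm1}$ at each crossing with $c$. In particular $T_c\in\M_\varphi$ if $\varphi(\tilde c)=1$.

In $\Sigma_n$ set $r_i=\tilde\rho_i$ and $\gamma_i=r_ir_{i+1}^{-1}$. Then $\gamma_i$ is the tangent lift of a simple loop isotopic to $c_i$, and $\Pi(\Sigma_n)$ is generated by $\zeta$ and the $\gamma_i$. We have
\begin{equation}\label{braid}
T_i(r_i)=r_{i+1},\qquad T_i(r_{i+1})=r_{i+1}r_i^{-1}r_{i+1},
\end{equation}
and $T_i$ fixes the other $r_j$. For $i<j<k$ the arc $\rho_{\{i,j,k\}}$ makes two half turns to the left, so its lift is $r_ir_j^{-1}r_k\zeta$. The arc which visits $\rho_k,\rho_j,\rho_i$ in this order has lift $r_kr_j^{-1}r_i\zeta^{-1}$.

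\subsection{Handles and slides.}\label{sub_handles}
Let $S=S_{g,1}$, with a marked boundary interval. A \emph{summand} of $S$ is a subsurface with one boundary component, meeting $\partial S$ in a subinterval of the marked interval. We write $\bs$ for boundary connected sum.

A \emph{handle} is an isotopy class of pairs $(\alpha,b)$, where $\alpha$ is a properly embedded arc whose two ends move in the marked interval, and $b$ is a simple closed curve crossing $\alpha$ once. The \emph{foot} $a$ of $\alpha$ is the closed curve formed by $\alpha$ and the segment between its ends. A neighbourhood $Y$ of $a\cup b$ is a summand of genus one, and $S=Y\bs S'$. The group $\M$ is transitive on handles, with stabiliser $\M(S')$. Handles are \emph{disjoint} if the sets $a\cup b$ can be chosen disjoint.

After cutting $S$ along $\alpha$, the foot becomes a boundary component. Cap it with a disc, and let $\hat a=\tilde a\zeta^{\pm1}$ be the lift of $a$ which extends over the disc. The capped surface retracts onto $S'$. Pushing the disc, with $b$ used to identify base points, gives a homomorphism $s\colon\Pi(S')\to\M$. We call $s(\gamma)$ the \emph{slide} along $\gamma$. Slides have the following properties.
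\begin{itemize}
\item[(S1)] $fs(\gamma)f^{-1}=s(f\gamma)$ for $f\in\M(S')$.
\item[(S2)] Slides fix $\alpha$ and are transitive on the curves crossing $\alpha$ once.
\item[(S3)] Modulo the normal closure of $\hat a$, the slide $s(\gamma)$ fixes $\Pi(S')$ pointwise and multiplies $\tilde b$ by $\gamma^{\pm1}$.
\end{itemize}
Indeed, by the Birman sequence the stabiliser of $\alpha$ is $s(\Pi(S'))\rtimes\M(S')$, which gives (S1) and (S2). Property (S3) holds because a slide is isotopic to the identity on the capped surface and drags the end of $b$ along $\gamma$. Note also that killing $\hat a$ and $\tilde b$ defines a retraction $\Pi(S)\to\Pi(S')$.

The surface $\Sigma_5$, and hence $\Sigma_n$ for odd $n\ge5$, has a \emph{standard handle}. Its foot $a$ is the boundary component of $\Sigma_{[1,4]}$ which meets $p$, and $b=c_4$. The curves $c_1,c_3,a$ bound a pair of pants, which becomes an annulus after capping. Rotating this annulus shows that
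\begin{equation}\label{push}
T_1T_3^{-1}=s(\gamma)^{\pm1},
\end{equation}
where $\gamma$ is the tangent lift of a nonseparating simple loop in $S'$ isotopic to $c_1$. The vector field along the circles of the annulus shows that $\hat a$ lies in the normal closure of $\tilde c_1$ and $\tilde c_3$.

Let $\varphi\colon\Pi(S)\to G$ be an epimorphism onto a finite group. A handle is \emph{trivial} if $\varphi(\hat a)=\varphi(\tilde b)=1$. In this case $\varphi$ maps $\Pi(S')$ onto $G$. If $\varphi$ kills $\tilde c_1,\dots,\tilde c_4$, then the standard handle is trivial. Let $E_\varphi$ be the group generated by the slides of all trivial handles along elements of $\ker\varphi$. It depends only on $\ker\varphi$, and by (S3) it is a normal subgroup of $\M_\varphi$.

Write $S=Y_1\bs\cdots\bs Y_g$, with a handle $\tau_i=(\alpha_i,b_i)$ in each $Y_i$. For an interval $I$, let $S_I$ be the sum of the $Y_i$ with $i\in I$. Any $k$ disjoint handles are ordered by the position of their feet, and are equivalent under $\M$ to $\tau_1,\dots,\tau_k$. Let $\sigma_i\in\M(S_{[i,i+1]})$ be the half twist which exchanges the two tori and sends $\tau_i$ to $\tau_{i+1}$. The $\sigma_i$ satisfy the braid relations, and $\sigma_i\in\M_\varphi$ if $\tau_i$ and $\tau_{i+1}$ are trivial. Repeated use of (S3) gives the next lemma.

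\begin{lemma}\label{row}
Suppose that $\tau_1,\dots,\tau_h$ are trivial, and set $Z=S_{[h+1,g]}$. Let $s_i$ be the slide homomorphism of $\tau_i$ in $S_{[i,g]}$. For $\xi_1,\dots,\xi_h\in\Pi(Z)$ define $\psi_{h+1}=\varphi$ and $\psi_i=\psi_{i+1}\circ s_i(\xi_i)$. Then $\tau_i$ is trivial for $\psi_{i+1}$, and every $\psi_i$ agrees with $\varphi$ on $\Pi(Z)$ and kills $\hat a_1,\dots,\hat a_h$. The values of $\psi_1$ on $\tilde b_1,\dots,\tilde b_h$ can be prescribed arbitrarily by the choice of the $\xi_i$.
\end{lemma}

\section{Permutation representations of $\Gamma_n$}
For $n\ge100$ set $\mu=2\lfloor n/14\rfloor$ and $\theta_n=2^{-\lfloor n/14\rfloor}$. Let $V$ be a finite dimensional orthogonal representation of $\Gamma_n$, and let $v\in V$ be fixed by $\Gamma_{[2,n]}$. For an arc $\rho=f(\rho_1)$ the vector $v_\rho=fv$ is well defined. For a subsurface $W$, let $P_W$ be the orthogonal projection onto the vectors fixed by $\M(W)$.

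Let $l<n$ be even. A \emph{sleeve of width $l$} for an arc $\rho$ is a subsurface $W\cong\Sigma_l$ in the interior of $\Sigma_n$, with connected complement, such that $\rho\cap W$ is a single segment joining the two boundary components of $W$. For example, if $|I|=l$ and $|I\cap J|=1$, then $\Sigma_I$, pushed into the interior, is a sleeve for $\rho_J$.

\begin{lemma}\label{avg}
\begin{itemize}
\item[(a)] Let $W,W'$ be sleeves of width $\mu$ for arcs $\rho,\rho'$. If the two arcs and the two sleeves lie in $f(\Sigma_{[1,3\mu]})$ for some $f\in\Gamma_n$, then
\[\|P_Wv_\rho-P_{W'}v_{\rho'}\|\le2\sqrt{\theta_n}\,\|v\|.\]
\item[(b)] If $\rho,\rho'$ are disjoint arcs whose union does not separate, then
\[\langle v_\rho,v_{\rho'}\rangle\ge\|P_{\Sigma_n}v\|^2-\theta_n\|v\|^2.\]
\end{itemize}
\end{lemma}
\begin{proof}
Cutting along an arc and the boundary of its sleeve leaves two connected surfaces, whose types depend only on the width $l$. So $\Gamma_n$ is transitive on such pairs, and $\nu_l=\|P_Wv_\rho\|^2$ depends only on $l$.

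Suppose that $\rho,\rho'$ have disjoint sleeves $W,W'$, each missing the other arc. Then $P_W$ and $P_{W'}$ commute, $P_W$ fixes $v_{\rho'}$, and $P_{W'}$ fixes $v_\rho$. Hence
\begin{equation}\label{private}
\langle v_\rho,v_{\rho'}\rangle=\langle P_Wv_\rho,P_{W'}v_{\rho'}\rangle.
\end{equation}

Let $\mathcal F$ be the family of all subsets of $[1,\mu]$ of one fixed odd cardinality, chosen so that $|\mathcal F|\ge2^\mu/\mu\ge\theta_n^{-1}$. For distinct $J,J'\in\mathcal F$ pick $j\in J\setminus J'$ and $j'\in J'\setminus J$. As $n\ge7\mu$, there are an increasing map $\kappa\colon[1,\mu]\to[1,n]$ and disjoint intervals $I,I'$ of length $3\mu$ which meet the image of $\kappa$ only in $\kappa(j)$ and $\kappa(j')$ respectively. A braid carries $(\rho_J,\rho_{J'})$ to $(\rho_{\kappa(J)},\rho_{\kappa(J')})$. Applying \eqref{private} with the sleeves $\Sigma_I,\Sigma_{I'}$ gives $\langle v_{\rho_J},v_{\rho_{J'}}\rangle\le\nu_{3\mu}$.

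All the arcs $\rho_J$, $J\in\mathcal F$, lie in the $\Gamma_{[1,\mu]}$-orbit of $\rho_1$. So their vectors have the same image under $P_{\Sigma_{[1,\mu]}}$, and
\begin{equation}\label{decay}
\nu_\mu\le\Big\|\frac1{|\mathcal F|}\sum_{J\in\mathcal F}v_{\rho_J}\Big\|^2\le\theta_n\|v\|^2+\nu_{3\mu}.
\end{equation}

In (a) we may assume $f=1$. Set $u=P_{\Sigma_{[1,3\mu]}}v$. Both $P_Wv_\rho$ and $P_{W'}v_{\rho'}$ have image $u$ under $P_{\Sigma_{[1,3\mu]}}$. By \eqref{decay} they are of the form $u+y$ and $u+y'$, where $y,y'$ are orthogonal to $u$ and have squared norm at most $\theta_n\|v\|^2$. This proves (a).

In (b) the orbit of the pair is determined by the order of its ends on $p$ and on $q$. So we may assume that it is a nonseparating pair in $\Sigma_{[1,3\mu]}$. There choose two disjoint curves, each crossing one arc once and missing the other, so that the complement of the arcs and curves is connected. This complement has genus at least $3\mu/2-4\ge\mu-2$. Adding genus $(\mu-2)/2$ to a neighbourhood of each curve gives sleeves of width $\mu$ to which \eqref{private} applies. Thus $\langle v_\rho,v_{\rho'}\rangle=\|u\|^2+\langle y,y'\rangle$, and (b) follows.
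\end{proof}

Let $e(\beta)$ denote the exponent sum of a braid $\beta$.

\begin{lemma}\label{ramsey}
Let $X$ be a finite $\Gamma_n$-set, $n-k\ge100$ and $\delta\ge56\,\theta_{n-k}$.
\begin{itemize}
\item[(a)] Let $A\subseteq X$ be $\Gamma_{[2,n]}$-invariant of density at least $\delta$, and set $A_i=T_{i-1}\cdots T_1A$. Then $A_1\cap\dots\cap A_k$ has density at least $(\delta/2)^k$.
\item[(b)] Let $t$ be a permutation of $X$ commuting with $\Gamma_n$. Suppose that $T_1x=tx$ on a set of density at least $\delta$. Then the points $x$ with $\beta x=t^{e(\beta)}x$ for all $\beta\in B_k$ have density at least $(\delta/2)^{k-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Apply Lemma \ref{avg}(b) to the indicator function of $A$, with the inner product given by the mean over $X$. If $A$ has density $d$, then $A_1\cap A_2$ has density at least $d^2-\theta_nd$. So its density in $A_1$ is at least $\delta-\theta_n$. Now $A_1$ is a $\Gamma_{[2,n]}$-set and $A_1\cap A_2$ is $\Gamma_{[3,n]}$-invariant, so we may repeat the argument. The total loss of relative density is at most $\sum_{j>n-k}\theta_j\le28\,\theta_{n-k}\le\delta/2$. This proves (a).

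For (b), apply (a) to the group $\Gamma_{[2,n]}$ and the set $\{x\mid T_1x=tx\}$. On a set of the stated density, the twists about $T_{j-1}\cdots T_2(c_1)$, $2\le j\le k$, all agree with $t$. These twists generate $B_k$, and $\beta\mapsto t^{-e(\beta)}\beta$ is a homomorphism.
\end{proof}

\begin{lemma}\label{fix}
Let $n$ be odd and sufficiently large, and let $X$ be a $\Gamma_n$-set with $|X|\le2^{n^2/10^4}$. Then $T_1x=T_3x=T_4x$ on a set of density at least $2^{-n/100}$.
\end{lemma}
\begin{proof}
Set
\[L_k(x)=\frac{|\Gamma_{[1,k]}x|}{|\Gamma_{[1,k-1]}x|},\qquad
R_k(x)=\frac{|\Gamma_{[k,n]}x|}{|\Gamma_{[k+1,n]}x|}.\]
These numbers are at least $1$, and $\prod_kL_k(x)R_k(x)\le|X|^2$. So for some $k\in[n/3,2n/3]$ the mean of $\log(L_kR_k)$ is at most $7n/10^4$. Put $\delta=2^{-14n/10^4}$. The set $X_0$ on which $L_kR_k\le1/\delta$ has density at least $1/2$. It is invariant under $\Gamma_{[1,k-1]}$ and $\Gamma_{[k+1,n]}$. All the errors $\theta_j$ below have $j\ge n/3-1$, so they are much smaller than $\delta^3$. Define
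\[X^-=\{x\mid T_{k-1}^{-1}x\in\Gamma_{[1,k-1]}x\},\qquad X^+=\{x\mid T_k^{-1}x\in\Gamma_{[k+1,n]}x\}.\]
The set $X^-$ is invariant under $\Gamma_{[k+1,n]}$, and $X^+$ under $\Gamma_{[k+2,n]}$.

For $x\in X_0$ the orbit $O=\Gamma_{[k+1,n]}x$ has density at least $\delta$ in $\Gamma_{[k,n]}x$. By Lemma \ref{avg}(b), the set $O\cap X^+=O\cap T_kO$ has density at least $\delta/2$ in $O$. In the same way $X^-$ has density at least $\delta/2$ in every $\Gamma_{[1,k-1]}$-orbit in $X_0$. Thus $X_1=X_0\cap X^-$ is a $\Gamma_{[k+1,n]}$-set of density at least $\delta/4$, in which $X^+$ has density at least $\delta/2$.

Let $x\in X^-\cap X^+$. It is fixed by elements $h_1=T_{k-1}w_1$ and $h_2=T_kw_2$, where $w_1\in\Gamma_{[1,k-1]}$ and $w_2\in\Gamma_{[k+1,n]}$. Here $w_1$ commutes with $h_2$, and $w_2$ with $T_{k-1}$. Therefore
\[h_1h_2h_1^{-1}h_2^{-1}=T_{k-1}T_kT_{k-1}^{-1}T_k^{-1}=T_k^{-1}T_{k-1},\]
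and so $T_{k-1}x=T_kx$.

Let $c$ be a boundary curve of $\Sigma_{[k,k+3]}$. It misses $c_k$ and crosses $\rho_k$ once. Cutting $\Sigma_{[k,n]}$ along $\rho_k$ gives $\Sigma_{[k+1,n]}$, and turns $c_k$ and $c$ into disjoint arcs $\rho_{k+1}$ and $\rho$ whose union does not separate. Take $f\in\Gamma_{[k+1,n]}$ with $f(\rho_{k+1})=\rho$, so that $f(c_k)=c$. By Lemma \ref{avg}(b), applied to $X_1$, the set $X_1\cap X^+\cap fX^+$ has density at least $\delta^3/32$ in $X$. Its points satisfy $T_kx=T_{k-1}x=T_cx$.

The pair $(c_k,c)$ is equivalent to $(c_1,c_3)$ under $\Gamma_n$. So $T_1x=T_3x$ on a set of density at least $\delta^3/32$. Now apply Lemma \ref{ramsey}(b) to $\Gamma_{[3,n]}$ and $t=T_1$, with three strands. We get $T_1x=T_3x=T_4x$ with density at least $(\delta^3/64)^2\ge2^{-n/100}$.
\end{proof}

The next two lemmas will be applied to the group of slides which fix a point.

\begin{lemma}\label{index}
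Let $n\ge100$, and let $K$ have finite index in $\Pi(\Sigma_n)$. Suppose that a proportion at least $\delta$ of the subgroups $f(K)$, $f\in\Gamma_n$, contain $\gamma_1$, where $\delta^5\ge2^{15}n\theta_n$. Then $K$ has index at most $4/\delta$.
\end{lemma}
\begin{proof}
Let $F$ be the set of cosets $Kr$, where $r$ is a path in the unit tangent bundle with the same ends as $r_1$. Its cardinality is the index of $K$. The group of loops at the end of $r_1$ acts transitively on $F$ from the right. It is generated by the $n$ loops
\[r_j^{-1}r_{j+1}\zeta\quad(1\le j<n),\qquad r_{n-2}^{-1}r_n\zeta,\]
since $\zeta$ is a word in the last three. Below, $\eta$ runs over these loops.

Let $\bar\Gamma$ be the finite image of $\Gamma_n$ in its action on paths modulo a characteristic finite index subgroup contained in $K$. Let $V$ be the space of maps $\bar\Gamma\to\mathbb R^F$, with the mean inner product and the action by right translation. Let $v(f)$ be the basis vector $Kf(r_1)$. Then $v_\rho(f)=Kf(\tilde\rho)$, and by hypothesis $\langle v_{\rho_1},v_{\rho_n}\rangle=\langle v_{\rho_1},v_{\rho_2}\rangle\ge\delta$.

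Set $W=\Sigma_{[1,\mu]}$, $W'=\Sigma_{[n-\mu+1,n]}$, $u=P_Wv_{\rho_1}$ and $u'=P_{W'}v_{\rho_n}$. By \eqref{private} we have $\|u\|^2\ge\delta$. Each $u(f)$ is an average of basis vectors, that is, a probability vector. A neighbourhood of $p$, $q$ and at most $3\mu$ of the arcs $\rho_i$ lies in an image of $\Sigma_{[1,3\mu]}$. So Lemma \ref{avg}(a) applies in each of the comparisons below. First, it gives $\|u-u'\|\le2\sqrt{\theta_n}$.

Define an isometry of $V$ by $(\eta*y)(f)=y(f)\cdot f(\eta)$. If the indices in $\eta$ exceed $\mu$, this isometry commutes with $P_W$. Moreover $r_1\eta$ is then the lift of an arc $\rho$ with sleeve $W$. So $\eta*u=P_Wv_\rho$, and $\|\eta*u-u\|\le2\sqrt{\theta_n}$. For the remaining $\eta$, the same argument with the lift $r_n\eta^{-1}$ gives $\|\eta*u'-u'\|\le2\sqrt{\theta_n}$. In all cases $\|\eta*u-u\|\le6\sqrt{\theta_n}$. Hence
\[D(f)=\sum_\eta\|u(f)\cdot f(\eta)-u(f)\|^2\]
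has mean at most $36n\theta_n$, and we may choose $f$ with
\[\|u(f)\|^2-\frac{\delta D(f)}{72n\theta_n}\ge\frac\delta2.\]
Then some entry of $u(f)$ is at least $\delta/2$, and $D(f)\le72n\theta_n/\delta\le\delta^4/256$.

The permutations $f(\eta)$ make $F$ a connected graph. Along its edges the entries of $u(f)$ change by at most $\delta^2/16$. If $|F|>4/\delta$, take a connected set of $\lfloor4/\delta\rfloor+1$ vertices containing the largest entry. All its entries are at least $\delta/4$, so their sum exceeds $1$, a contradiction.
\end{proof}

\begin{lemma}\label{gap}
Let $9\le k<n$ with $k$ odd. Let $K\subseteq\Pi(\Sigma_n)$ be a subgroup of index less than $2^{\lfloor k/4\rfloor-1}$ which is invariant under $B_k'=[B_k,B_k]$. Then the normal core of $K$ contains $\gamma_1,\dots,\gamma_{k-1}$.
\end{lemma}
\begin{proof}
Consider the cosets $Kr$ of paths $r$ starting at $p$ and ending at $p$ or at $q$. Let $r_i$ act on them from the right as an involution, multiplying by $r_i$ or by $r_i^{-1}$ according to the endpoint. The group $B_k'$ acts on these cosets. Put $N=k-2$, and let $B_N$ act through $\beta\mapsto\beta T_{k-1}^{-e(\beta)}$. Its action on $r_1,\dots,r_N$ is still given by \eqref{braid}.

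Let $z$ be a coset fixed by $T_i,\dots,T_{N-1}$. These braids are transitive on increasing pairs, so the points $zr_j$, $i\le j\le N$, are either all equal or all distinct. Suppose that they are distinct and that $i\le N-2$. Then the points $zr_ir_j$, $j>i$, are distinct too. For otherwise $zr_ir_{i+1}=zr_ir_{i+2}$. Applying $T_i$ gives $zr_ir_{i+1}=zr_{i+1}r_{i+2}$, whence $zr_i=zr_{i+1}$.

Let $y\in K\backslash\Pi(\Sigma_n)$ be fixed by $B_k'$, and suppose that $yr_1\ne yr_2$. Put $h=\lfloor k/4\rfloor-1$. Two of the $2^h$ points
\[yr_{j_1}\cdots r_{j_h},\qquad j_t\in\{4t-3,4t-1\},\]
coincide. Cancelling common final letters gives $zr_{4t-3}=z'r_{4t-1}$ for some $t$, where $z,z'$ are points of the same form with $t-1$ letters. Applying $T_{4t-3}$ gives $zr_{4t-2}=z'r_{4t-1}=zr_{4t-3}$. But by the previous paragraph and induction, the points $zr_j$, $j\ge4t-3$, are distinct. This contradiction shows that $y\gamma_1=y$. The loops $\gamma_1,\dots,\gamma_{k-1}$ lie in one $B_k'$-orbit, so they all fix $y$.

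The group $\Pi(\Sigma_n)$ is generated by these loops together with the elements $\zeta$, $\gamma_1\gamma_3\cdots\gamma_k$ and $\gamma_j$ for $j>k$, which are fixed by $B_k$. It therefore preserves the set of cosets in $K\backslash\Pi(\Sigma_n)$ fixed by $B_k'$. This set contains $K$, so it consists of all cosets, and the lemma follows.
\end{proof}

\section{The groups $\M_\varphi$}
In this section $S=S_{g,1}$, $\varphi\colon\Pi(S)\to G$ is an epimorphism onto a finite group, and $\ell=\lceil10\log|G|\rceil+100$.

\begin{lemma}\label{exist}
Every summand of genus $\ell$ contains a summand $\Sigma_5$ on which $\varphi$ kills $\tilde c_1,\dots,\tilde c_4$. In particular it contains a trivial handle.
\end{lemma}
\begin{proof}
Identify the summand with $\Sigma_n$, where $n=2\ell+1$. Extend $\varphi$ to paths from $p$ to $q$ by $\varphi(r)=\varphi(rr_1^{-1})$. The maps $\varphi\circ f$, $f\in\Gamma_n$, form a finite $\Gamma_n$-set. Some value is taken on $r_1$ with density at least $1/|G|\ge56\,\theta_{n-5}$. By Lemma \ref{ramsey}(a) there is $f$ with $\varphi(fr_1)=\dots=\varphi(fr_5)$. Take $f(\Sigma_{[1,5]})$.
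\end{proof}

Let $\W$ be the simplicial complex whose simplices are the sets of disjoint trivial handles.

\begin{lemma}\label{conn}
If $g\ge7\ell+2$, then $\W$ is connected and simply connected.
\end{lemma}
\begin{proof}
Lickorish's generators of $\M$ consist of two twists in each $Y_i$ and one in each $S_{[i,i+1]}$. Those lying in $S_I$ generate $\M(S_I)$. Take Wajnryb's presentation \cite{Waj}, and add Humphries' relations expressing the redundant Lickorish generators (see \cite[Sections 4.4 and 5.2]{FM}). Every relator is a braid or commutation relation between two generators, or is supported on three consecutive tori. So it involves at most four of the $Y_i$. Let $\mathcal C$ be the Cayley $2$-complex of this presentation. It is simply connected.

Fix seven disjoint intervals $I_1,\dots,I_7\subseteq[3,g]$ of length $\ell$. Let $C$ be a cell of $\mathcal C$ with a vertex $f$. At least three of the $I_j$ are avoided by all the generators labelling the edges of $C$. For these $j$ the summand $f(S_{I_j})$ does not depend on the choice of $f$. Let $\W(C)\subseteq\W$ be the join, over these $j$, of the sets of trivial handles in $f(S_{I_j})$. The sets are nonempty by Lemma \ref{exist}, so $\W(C)$ is connected and simply connected. If $C'$ is a face of $C$, then $\W(C)\subseteq\W(C')$. By induction over skeleta we obtain a map $\Phi\colon\mathcal C\to\W$ which sends each simplex $C_0\subset\dots\subset C_i$ of the barycentric subdivision into $\W(C_0)$.

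Say that $f$ \emph{carries} the handles $f(\tau_1)$ and $f(\tau_2)$. If $f$ carries a vertex or an edge of $\W$, then $\W(f)$ lies in its link. Every vertex is carried by some $f$, so $\W$ is connected.

Suppose that $f$ and $f'$ carry the same vertex $\tau$. Then $f^{-1}f'$ lies in $\{1,\sigma_1\}\,\M(S_{[2,g]})\,\{1,\sigma_1^{-1}\}$. So $f$ and $f'$ are joined by a path whose vertices $h$ all satisfy $\tau\subset h(S_{[1,2]})$, and $\Phi$ maps this path into the star of $\tau$. Given an edge loop in $\W$, choose a carrier for each edge and join consecutive carriers by such paths. The image under $\Phi$ of the resulting loop is homotopic to the given loop, which is therefore contractible.
\end{proof}

\begin{lemma}\label{crit}
Let $g\ge7\ell+2$, and let $(\alpha,b)$ be a trivial handle with complement $S'$. Suppose that a subgroup $L\subseteq\M_\varphi$ contains $s(\Pi(S')\cap\ker\varphi)$ and an element $T_bw$ with $w\in\M(S')$. Then $L$ is transitive on trivial handles and contains $E_\varphi$. Moreover, $E_\varphi$ itself is transitive on trivial handles.
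\end{lemma}
\begin{proof}
Call an arc \emph{good} if it lies in the $L$-orbit of $\alpha$. By (S2) and (S3), every trivial handle whose arc is good lies in the $L$-orbit of $(\alpha,b)$. We have $(T_bw)^{\pm1}(\alpha)=T_b^{\pm1}(\alpha)$. Hence, if $(\alpha',b')$ is trivial and $\alpha'$ is good, then $T_{b'}^{\pm1}(\alpha')$ is good.

Let $\alpha'$ be good. Let $\beta$ be a disjoint arc whose ends alternate with those of $\alpha'$, and suppose that its foot $c$ satisfies $\varphi(\hat c)=1$. The two arcs span a one-holed torus. In it there is a curve $d$, crossing each arc once, with $\beta=T_d^{\pm1}(\alpha')$. Then $\hat c$ is obtained from $\hat a'$ by inserting one copy of $\tilde d^{\pm1}$. Thus $\varphi(\tilde d)=1$, and $\beta$ is good.

Now take two disjoint trivial handles, which we may assume to be $\tau_1,\tau_2$. The complement of $\alpha_1\cup\alpha_2$ in $S_{[1,2]}$ is connected. So it contains an arc $\beta$ with one end between the ends of $\alpha_1$ and the other between the ends of $\alpha_2$. Let $c$ be its foot. Since both handles are trivial, $\varphi(\hat c)$ is a power of $\varphi(\zeta)$. The twist about $a_1$ fixes $\alpha_1$ and $\alpha_2$, and multiplies $\varphi(\hat c)$ by $\varphi(\tilde a_1)^{\pm1}=\varphi(\zeta)^{\pm1}$. So we may arrange that $\varphi(\hat c)=1$. By the previous paragraph, $\alpha_1$ is good if and only if $\alpha_2$ is. Since $\W$ is connected, $L$ is transitive on trivial handles. Hence it contains all the generators of $E_\varphi$.

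Finally, take the standard handle of a summand $\Sigma_5$ given by Lemma \ref{exist}. By \eqref{push} we have $T_3T_1^{-1}\in E_\varphi$. Conjugation by $T_3T_4\in\M_\varphi$ gives
\begin{equation}\label{t41}
T_4T_1^{-1}\in E_\varphi .
\end{equation}
So $L=E_\varphi$ satisfies the hypothesis.
\end{proof}

\begin{lemma}\label{abel}
If $g\ge24\ell$, then $\M_\varphi/E_\varphi$ is abelian.
\end{lemma}
\begin{proof}
Put $h=g-8\ell$. By Lemma \ref{exist} we may assume that $\tau_1,\dots,\tau_h$ are trivial. Set $Z=S_{[h+1,g]}$ and $\Lambda=\M_\varphi\cap\M(Z)$. Applying Lemma \ref{crit} to $S_{[i,g]}$ for $i=1,\dots,h$ gives $\M_\varphi=E_\varphi\Lambda$.

We claim that $\M_{\psi_i}=E_{\psi_i}\Lambda$ for all the homomorphisms of Lemma \ref{row}. Suppose that this holds for $\psi=\psi_{i+1}$, and set $k=s_i(\xi_i)$. For $f\in\Lambda$, property (S1) gives
\[f=s_i\big(f(\xi_i)\xi_i^{-1}\big)\,kfk^{-1},\]
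and the first factor lies in $E_\psi$. So $\M_\psi=E_\psi\,k\Lambda k^{-1}$. Conjugation by $k^{-1}$ gives the claim for $\psi_i=\psi\circ k$.

The summand $S_{[1,16\ell]}$ is the complement of a disc in the boundary of a handlebody with meridians $a_i$. This handlebody is homeomorphic to $Z\times[0,1]$. So $S_{[1,16\ell]}$ contains a summand $Z'\cong Z$ whose fundamental group maps isomorphically onto the free group on $b_1,\dots,b_{16\ell}$ obtained by killing the $a_i$. By Lemma \ref{row} we may therefore choose $\psi=\psi_1$ so that its restrictions to $\Pi(Z')$ and $\Pi(Z)$ correspond under $Z'\cong Z$.

Write $x'\in\Pi(Z')$ for the copy of $x\in\Pi(Z)$, and let $\partial$ be a lift of the boundary loop of $Z$. The half twist $\sigma$ exchanging $Z'$ and $Z$ acts by $x'\mapsto x$ and $x\mapsto\partial^{-1}x'\partial$. Let $T$ be the twist about $\partial Z$, or its inverse, acting by $x\mapsto\partial x\partial^{-1}$. Then $\sigma T\in\M_\psi$, and it conjugates $\Lambda$ into $\M(Z')$. Thus two commuting subgroups both map onto $\M_\psi/E_\psi$. Hence this group, which is isomorphic to $\M_\varphi/E_\varphi$, is abelian.
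\end{proof}

\begin{lemma}\label{extend}
Let $g\ge7\ell+4$, and suppose that $\tau_1,\tau_2,\tau_3$ are trivial. Then every homomorphism from $\M_\varphi\cap\M(S_{[2,g]})$ to an abelian group extends to $\M_\varphi$.
\end{lemma}
\begin{proof}
Adjacent vertices of $\W$ are related by a conjugate of $\sigma_1$ lying in $\M_\varphi$. By Lemma \ref{conn}, $\M_\varphi$ is transitive on vertices. The same argument in $S_{[2,g]}$ and $S_{[3,g]}$ shows that it is transitive on edges and on triangles. It preserves the order of the vertices of each simplex.

Set $\Lambda_i=\M_\varphi\cap\M(S_{[i+1,g]})$, the stabiliser of $\{\tau_1,\dots,\tau_i\}$. Since $\W$ is simply connected, Brown's theorem \cite{Brown} presents $\M_\varphi$ as the quotient of $\Lambda_1*\langle\sigma_1\rangle$ by the relations coming from one edge and one triangle. The edge $\{\tau_1,\tau_2\}$ says that $\sigma_1$ commutes with $\Lambda_2$. The other sides of the triangle $\{\tau_1,\tau_2,\tau_3\}$ are the images of this edge under $\sigma_2$ and $\sigma_1\sigma_2$, and the triangle says that $\sigma_1\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2$. So a homomorphism $\chi$ from $\Lambda_1$ to an abelian group extends by $\chi(\sigma_1)=\chi(\sigma_2)$.
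\end{proof}

\section{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{ThmB}.]
Let $X=\M/H$ and $S=\Sigma_n$ with $n=2g+1$, so that $m\le2^{n^2/10^4}$. Put $\delta=2^{-n/100}$. We may replace $H$ by any conjugate. Since $g$ is large, we have $g\ge24\ell$ for groups of order at most $m^{6/g}$, and $g\ge\ell$ for groups of order at most $m^{12/g}$.

\medskip\noindent{\bf Step 1: construction of $\varphi$.}
Let $(\alpha,b)$ be the standard handle, with complement $S'$ and slide homomorphism $s$. Identify $S'$ with $\Sigma_{n-2}$ so that the loop in \eqref{push} becomes $\gamma_1^{\pm1}$. The twist $T_1$ keeps its meaning. From now on $\gamma_i$, $B_k$ and $\Sigma_I$ refer to $S'$. By Lemma \ref{fix}, some $\M(S')$-orbit $O\subseteq X$ contains a set of density at least $\delta$ on which
\[s(\gamma_1)x=x\qquad\textrm{and}\qquad T_1x=T_bx.\]
For $x\in O$ set $K_x=\{\gamma\in\Pi(S')\mid s(\gamma)x=x\}$. By (S1) we have $K_{fx}=f(K_x)$. By Lemma \ref{index}, each $K_x$ has index at most $4/\delta$.

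Let $k\in\{g,g+1\}$ be odd. By Lemma \ref{ramsey}(b) with $t=T_b$, there is $x\in O$ with $\beta x=T_b^{e(\beta)}x$ for all $\beta\in B_k$. We take $H$ to be the stabiliser of $x$. The group $B_k'$ fixes $x$, so it preserves $K_x$. By Lemma \ref{gap}, the normal core $R'$ of $K_x$ contains $\gamma_1,\dots,\gamma_{k-1}$. Set $G=\Pi(S')/R'$. Extend the projection $\varphi'\colon\Pi(S')\to G$ to $\varphi\colon\Pi\to G$ by making $(\alpha,b)$ trivial.

\medskip\noindent{\bf Step 2: the order of $G$.}
Put $h=\lfloor k/5\rfloor\ge g/6$. The standard handles of the subsurfaces $\Sigma_{[5i-4,5i]}$, $i\le h$, are disjoint and trivial. Let $Z$ be their complement in $S'$. By Lemma \ref{row} there are $|G|^h$ homomorphisms $\varphi'\circ f$, $f\in\M(S')$, which agree with $\varphi'$ on $\Pi(Z)$.

The group $G$ acts faithfully and transitively on the cosets of $K_x$. So each $\varphi'\circ f$ defines an action of $\Pi(S')$ on this set, in which the base point has stabiliser $K_{f^{-1}x}$. If two of these stabilisers coincide, the two actions are conjugate by a permutation fixing the base point. This permutation commutes with $\varphi'(\Pi(Z))=G$, so it is the identity, and the two homomorphisms are equal. Therefore $|G|^h\le|O|\le m$, and $|G|\le m^{6/g}$.

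The group $H\cap\M_\varphi$ contains $s(R')$ and $T_bT_1^{-1}$. By Lemma \ref{crit} we have $E_\varphi\subseteq H$.

\medskip\noindent{\bf Step 3: invariance.}
Among all epimorphisms $\varphi$ with $|G|\le m^{6/g}$ and $E_\varphi\subseteq H$, choose one with $|G|$ minimal. By Lemma \ref{abel} we have $[\M_\varphi,\M_\varphi]\subseteq H$. Let $f\in H$, $R=\ker\varphi$ and $R_1=f(R)$. Then $E_{\varphi\circ f^{-1}}=fE_\varphi f^{-1}\subseteq H$.

Apply Lemma \ref{exist} to $\Pi\to\Pi/(R\cap R_1)$, and let $S''$ be the complement of the resulting standard handle. Both $R$ and $R_1$ contain the kernel of the retraction $\Pi\to\Pi(S'')$. Hence
\[RR_1\cap\Pi(S'')=(R\cap\Pi(S''))\,(R_1\cap\Pi(S'')),\]
and the slides along this group lie in $H$. So does the element in \eqref{t41}. Let $\psi$ be the projection $\Pi\to\Pi/RR_1$. Lemma \ref{crit}, applied to $H\cap\M_\psi$, gives $E_\psi\subseteq H$. By minimality $R_1=R$. This proves (1).

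\medskip\noindent{\bf Step 4: maximal subgroups.}
Let $H$ be maximal. Then $G\ne1$, because $\M$ is perfect. Enlarge $\ker\varphi$ to a maximal proper $H$-invariant normal subgroup $\ker\psi$ of $\Pi$. The quotient is characteristically simple, so it is a power of a simple group. If $\M$ preserved $\ker\psi$, then by Lemma \ref{exist} every handle would be trivial for $\psi$. By (S3), $\psi$ would then be trivial. So $\M_{\ker\psi}$ is a proper subgroup containing $H$, and (2) follows.
\end{proof}

For the proof of Theorem \ref{ThmA} we need three more lemmas. Let $\K$ and $\J$ be the kernels of the actions of $\M$ on the largest nilpotent quotients of $\pi$ of class $2$ and $3$ respectively. By Johnson \cite{J2} and the lantern relation, $\K$ is generated by the twists about curves bounding subsurfaces of genus $1$ or $2$.

\begin{lemma}\label{nil}
For $g\ge2$, every finite index subgroup of $\M$ containing $\J$ is a congruence subgroup.
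\end{lemma}
\begin{proof}
Let $N$ be a finitely generated nilpotent group and $\Lambda\subseteq\mathrm{Out}(N)$. Suppose that the image of $\Lambda$ in $\mathrm{Aut}(N^{\mathrm{ab}})$ has the congruence subgroup property. By \cite[Theorem 4]{Kl} (see also \cite{BL}), every finite index subgroup of $\Lambda$ then contains the kernel of $\Lambda\to\mathrm{Out}(Q)$ for some finite characteristic quotient $Q$ of $N$.

Take for $N$ the largest quotient of class $3$ of $\pi*\langle z\rangle$, with $\M$ fixing $z$. The centraliser of $z$ in $N$ is generated by $z$ and the centre, so $\M/\J$ embeds in $\mathrm{Out}(N)$. Its image in $\mathrm{Aut}(N^{\mathrm{ab}})$ is $\Sp(2g,\Z)$, which has the congruence subgroup property \cite{BMS}. Finally, some congruence subgroup of $\M$ acts trivially on $Q$.
\end{proof}

A \emph{framing} of $S$ is a homomorphism $\omega\colon\Pi\to\Z$ with $\omega(\zeta)=1$. It defines a quadratic form on $H_1(S,\Z_2)$, equal to $\omega(\tilde c)+1$ on a simple closed curve $c$ \cite{J1}. Hence it has an Arf invariant. Separating twists preserve every framing, so $\J\subseteq\K\subseteq\M_\omega$. Randal-Williams \cite{RW} showed that $\M_\omega$ has abelianisation $\Z_{24}$ for $g\ge7$. We need to know that $\J$ dies in it.

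\begin{lemma}\label{framed}
If $g\ge7$ and $\omega$ has Arf invariant $0$, then $\J\subseteq[\M_\omega,\M_\omega]$.
\end{lemma}
\begin{proof}
Let $\chi$ be the abelianisation map of $\M_\omega$, written additively. For $h\ge2$, two framings of $S_{h,1}$ with the same Arf invariant differ by a mapping class \cite[Theorem 2.9]{RW}. It follows that every framed $S_{h,1}$ with $h\le g-2$ embeds in $(S,\omega)$, uniquely up to $\M_\omega$. In particular $\chi$ takes a common value $t$ on the twists about all curves which have winding number $0$ and cross another such curve once.

Let $c$ bound a subsurface of genus $h$ and Arf invariant $\epsilon$. If $2\le h\le g-2$, then $\chi(T_c)$ depends only on $(h,\epsilon)$; call it $F(h,\epsilon)$. The lantern relation for three disjoint subsurfaces of genera $1,2,2$ shows that this is also true for $h=1$. For three disjoint subsurfaces of types $x,y,z\in\Z\times\Z_2$ and total genus at most $g-2$, the lantern relation reads
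\begin{equation}\label{lantern}
\begin{split}
F(x+y+z)&+F(x)+F(y)+F(z)\\ &=F(x+y)+F(x+z)+F(y+z).
\end{split}
\end{equation}

The fibre surface of the $(i,j)$ torus knot has genus $h=(i-1)(j-1)/2$. Its monodromy is a product of twists about $2h$ vanishing cycles, which form a basis of homology, and the $ij$-th power of the monodromy is the boundary twist (see \cite{AGV}). Frame the surface so that these cycles have winding number $0$. The quadratic form is then the Seifert form modulo $2$, so its Arf invariant $\epsilon$ is that of the knot. We use the six knots below, whose cycles form the Dynkin diagrams $A_2,A_4,A_6,A_8,E_6,E_8$. In each case $F(h,\epsilon)=2hij\,t$.
\[
\begin{array}{c|cccccc}
(i,j)&(2,3)&(2,5)&(2,7)&(2,9)&(3,4)&(3,5)\\ \hline
(h,\epsilon)&(1,1)&(2,1)&(3,0)&(4,0)&(3,1)&(4,0)\\
F(h,\epsilon)&12t&40t&84t&144t&72t&120t
\end{array}
\]
The two values of $F(4,0)$ give $24t=0$. Apply \eqref{lantern} with $x=(1,0)$, $y=(1,1)$, and $z=(1,1)$ or $z=(1,0)$. We get $F(2,0)-F(1,0)=28t$ and $F(2,0)-2F(1,0)=4t$. So $F(1,0)=0$ and $F(2,0)=4t$. Altogether
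\begin{equation}\label{values}
F(h,\epsilon)=\big(2h(h-1)+12\epsilon\big)\,t\qquad\textrm{for }h=1,2.
\end{equation}

Since $\omega$ has Arf invariant $0$, we can embed $S$ in a Heegaard surface of the $3$-sphere so that the quadratic form of $\omega$ is the self-linking form modulo $2$. Morita \cite{Mor} proved that the Casson invariant of the reglued manifold is a homomorphism $\lambda\colon\K\to\Z$. He also proved that there is a homomorphism $d\colon\K\to\Z$ with $d(T_c)=4h(h-1)$, such that $d=\pm24\lambda$ on $\J$. By Casson's surgery formula, $\lambda(T_c)$ is congruent modulo $2$ to the Arf invariant of the knot $c$, which is $\epsilon$. So \eqref{values} gives $\chi=(d/2+12\lambda)\,t$ on $\K$. This vanishes on $\J$.
\end{proof}

\begin{lemma}\label{central}
Let $S^+=F\bs S$, where $F$ and $S$ have genus $g\ge3$, and let $X$ be a finite $\M(S^+)$-set. Then some congruence subgroup $\Delta$ of $\M(S)$ acts on $X$ by permutations commuting with $\M(S^+)$.
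\end{lemma}
\begin{proof}
Take a handle $(\alpha,b)$ in $F$, with complement $S'\supset S$. Let $R$ be the kernel of the action of $\Pi(S')$ on $X$ by slides. It is $\M(S')$-invariant by (S1). Let $\Delta$ be the kernel of the action of $\M(S)$ on the finite group $\Pi(S)/(R\cap\Pi(S))$.

Using a framing $\omega$ of $S$, write this finite group as a quotient of $\Z_r\times\pi/N$, with $N$ characteristic of finite index. Then $\Delta$ contains every class which fixes $\omega$ modulo $r$ and acts trivially on $\pi/N$. By Lemma \ref{nil}, $\Delta$ is a congruence subgroup.

The group $\Delta$ acts trivially on $\Pi(S')/R$. So by (S1) its action on $X$ commutes with all slides. It also commutes with $T_b$, and hence by (S2) with the twist about every curve crossing $\alpha$ once. These twists generate $\M(S^+)$. Indeed, $\M(S^+)$ is generated by $T_b$ and the twists about curves $c$ which are nonseparating in the surface cut along $\alpha$. For such a curve choose $b'$ crossing $\alpha$ and $c$ once each. Then $b''=T_c(b')$ crosses $\alpha$ once, and $T_c=T_{b'}T_{b''}T_{b'}^{-1}$.
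\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}.]
{\bf Case $S=S_{g,1}$.} Let $H$ have index at most $2^{g^2/2500}$, and let $\varphi$ be given by Theorem \ref{ThmB}(1). Then $H\cap\M_\varphi$ is the kernel of a homomorphism $\chi$ from $\M_\varphi$ to a finite abelian group. By Lemma \ref{exist} we may assume that the first two handles of $S$ are trivial.

Form $S^+=F\bs S$ with $F$ of genus $g$. Extend $\varphi$ to $\varphi^+$ by making a row of $g$ handles of $F$ trivial. Adding these handles one at a time and using Lemma \ref{extend}, we extend $\chi$ to a homomorphism $\chi^+$ on $\M_{\varphi^+}$. Set $X=\M(S^+)/\ker\chi^+$. This is a finite transitive $\M(S^+)$-set. The stabiliser in $\M(S)$ of its base point $x_0$ is $\ker\chi\subseteq H$.

Let $\omega$ be the framing of $F$ which kills $\hat a_i$ and $\tilde b_i$ for the $g$ new handles. It has Arf invariant $0$. The restriction of $\varphi^+$ to $\Pi(F)$ factors through $\omega$, so $\M_\omega\subseteq\M_{\varphi^+}$. Hence $[\M_\omega,\M_\omega]$ fixes $x_0$. By Lemmas \ref{framed} and \ref{nil}, the stabiliser of $x_0$ in $\M(F)$ is a congruence subgroup.

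A mapping class of $S^+$ carries $F$ to $S$. So some congruence subgroup $\Delta_0$ of $\M(S)$ fixes a point of $X$. Let $\Delta$ be given by Lemma \ref{central}. The elements of $\Delta\cap\Delta_0$ fix a point of $X$ and commute with a transitive group, so they act trivially. In particular they fix $x_0$. Thus $H$ contains the congruence subgroup $\Delta\cap\Delta_0$.

\medskip\noindent{\bf Case $S=S_{g,0}$.} Let $D$ be the kernel of $\M(S_{g,1})\to\M(S_{g,0})$. We claim that the kernel of the induced map of congruence completions is the closure of $D$. This map factors through the congruence completion for the once punctured surface. The kernel of the first factor is the closure of the group generated by the boundary twist, because the centraliser of the boundary loop in the profinite completion of $\pi$ is topologically generated by that loop. The kernel of the second factor is the closure of the point pushing subgroup, by the procongruence Birman exact sequence (\cite{HM}; see \cite[Corollary 4.7]{Boggi}). This proves the claim.

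By the first case, the preimage of $H$ in $\M(S_{g,1})$ is a congruence subgroup containing $D$. By the claim, its closure is the preimage of an open subgroup of the congruence completion of $\M(S_{g,0})$. This open subgroup meets $\M(S_{g,0})$ in $H$, so $H$ is a congruence subgroup.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \emph{Singularities of differentiable maps, Vol. II}, Birkh\"auser, 1988.
\bibitem{Asada} M. Asada, \emph{The faithfulness of the monodromy representations associated with certain families of algebraic curves}, J. Pure Appl. Algebra 159 (2001).
\bibitem{BMS} H. Bass, J. Milnor and J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_n$ $(n\ge3)$ and $Sp_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).
\bibitem{BL} D. E.-C. Ben-Ezra and A. Lubotzky, \emph{The congruence subgroup problem for finitely generated nilpotent groups}, J. Group Theory 25 (2022).
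\bibitem{BGP} A. J. Berrick, V. Gebhardt and L. Paris, \emph{Finite index subgroups of mapping class groups}, Proc. London Math. Soc. 108 (2014).
\bibitem{Boch} A. Bochert, \emph{Ueber die Zahl der verschiedenen Werthe, die eine Function gegebener Buchstaben durch Vertauschung derselben erlangen kann}, Math. Ann. 33 (1889).
\bibitem{Boggi} M. Boggi, \emph{Congruence topologies on the mapping class group}, J. Algebra 546 (2020); arXiv:1804.06322.
\bibitem{Brown} K. S. Brown, \emph{Presentations for groups acting on simply-connected complexes}, J. Pure Appl. Algebra 32 (1984).
\bibitem{DDH} S. Diaz, R. Donagi and D. Harbater, \emph{Every curve is a Hurwitz space}, Duke Math. J. 59 (1989).
\bibitem{DT} N. M. Dunfield and W. P. Thurston, \emph{Finite covers of random $3$-manifolds}, Invent. Math. 166 (2006).
\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
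\bibitem{HVW} O. Harr, M. Vistrup and N. Wahl, \emph{Disordered arcs and Harer stability}, arXiv:2211.03858.
\bibitem{HV} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. 17 (2017).
\bibitem{HM} Y. Hoshi and S. Mochizuki, \emph{On the combinatorial anabelian geometry of nodally nondegenerate outer representations}, Hiroshima Math. J. 41 (2011).
\bibitem{Iva} N. V. Ivanov, \emph{Fifteen problems about the mapping class groups}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.
\bibitem{J1} D. Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. 22 (1980).
\bibitem{J2} D. Johnson, \emph{The structure of the Torelli group II}, Topology 24 (1985).
\bibitem{Kent} A. E. Kent, \emph{Congruence kernels around affine curves}, J. Reine Angew. Math. 713 (2016); arXiv:1109.1267.
\bibitem{KP} D. Kielak and E. Pierro, \emph{On the smallest non-abelian quotient of mapping class groups}, Groups Geom. Dyn. 14 (2020).
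\bibitem{Kl} A. Klukowski, \emph{Congruence subgroup property for nilpotent groups and subsurface subgroups of mapping class groups}, arXiv:2411.06867.
\bibitem{Mor} S. Morita, \emph{Casson's invariant for homology $3$-spheres and characteristic classes of surface bundles I}, Topology 28 (1989).
\bibitem{Paris} L. Paris, \emph{Small index subgroups of the mapping class group}, J. Group Theory 13 (2010).
\bibitem{Put} A. Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. 23 (2023).
\bibitem{RW} O. Randal-Williams, \emph{Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces}, J. Topol. 7 (2014).
\bibitem{Sz} B. Szepietowski, \emph{On finite index subgroups of the mapping class group of a nonorientable surface}, Glas. Mat. 49 (2014).
\bibitem{Waj} B. Wajnryb, \emph{A simple presentation for the mapping class group of an orientable surface}, Israel J. Math. 45 (1983).
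\end{thebibliography}
\end{document}
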